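\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cross}{\operatorname{Cross}}

\begin{document}

\title[The Harris criterion for nodal domains]{The Harris criterion and the Fisher exponent for nodal domains of Gaussian fields}
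\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Cardy's formula for the nodal domains of Gaussian fields on the triangular lattice whose correlations are weak but have arbitrarily long range. We assume that the spectral density is a constant plus a nonnegative function with threefold symmetry and small $L^q$ norm, for some $q>4$. The covariance may change sign, and no rate of decay is required. The convergence is uniform over this class, and uniform convergence fails for $q<4$. The value $q=4$ corresponds to the threshold $|x|^{-3/2}$ predicted by Weinrib. For the same fields, the connectivity and volume distributions of the nodal domains have the tails given by the Fisher exponent $187/91$. The results apply to band-limited random waves sampled on a sufficiently coarse lattice.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The connectivity measure and the percolation model}

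Let $F$ be a centred stationary Gaussian field on the plane. Its \emph{nodal domains} are the components of $\{F\neq0\}$, and the \emph{connectivity} of a domain is the number of domains adjacent to it. Under mild conditions, among the domains in a large ball the proportion with connectivity $k$ tends to a limit $\mu_\Gamma(k)$ \cite{SaWi}, and the proportion with area less than $t$ tends to a limit $\Psi(t)$ \cite{BeWi}. Beliaev, Muirhead and Wigman \cite{BMW} proved that $\mu_\Gamma$ has mean two exactly when all nodal domains are bounded. They also recorded the prediction
\begin{equation}\label{eq:fisher}
\mu_\Gamma(k)\approx k^{-187/91},
\end{equation}
in which $187/91$ is the Fisher exponent of critical percolation. Behind \eqref{eq:fisher} is the conjecture of Bogomolny and Schmit \cite{BS02} that large nodal domains behave like critical percolation clusters.

These predictions were made for random waves, whose covariance changes sign and is not integrable. They therefore assert that such long-range dependence is invisible at large scales. That assertion is the subject of this paper.

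\subsection{The Harris criterion}

Extending an argument of Harris \cite{Ha}, Weinrib \cite{We} predicted that correlations of order $|x|^{-a}$ preserve the universality class of planar percolation if $a>3/2$, and change it if $a<3/2$. Bogomolny and Schmit \cite{BS07} argued that oscillating correlations can be harmless even when they decay more slowly. Beliaev, Muirhead and Rivera \cite{BMR} gave another heuristic derivation of the criterion, from a covariance formula for topological events.

For Gaussian fields, box-crossing estimates were first proved by Beffara and Gayet \cite{BG}, and the critical level is known to be zero in great generality \cite{MRV}. Neither result identifies the universality class. Cardy's formula was proved by Smirnov \cite{Sm} for independent site percolation on the triangular lattice. It has been extended to some special dependent models \cite{CNS,CL} and, in a recent preprint, to Voronoi percolation \cite{OAI}. For the high-temperature Ising model there are box-crossing estimates \cite{BG2} and a heuristic derivation \cite{Fe}. We know of no proof of Cardy's formula for a field with non-summable correlations.

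\subsection{Cardy's formula under a spectral condition}

Let $\tau=e^{2\pi i/3}$ and let $\T=\Z+\tau\Z$ be the triangular lattice. Spectral densities of fields on $\T$, and their norms, are taken with respect to the uniform probability measure on the dual torus.

\begin{definition}[Weakly correlated fields]
A centred stationary Gaussian field $f$ on $\T$ is \emph{$(q,\eps)$-weakly correlated} if its law is invariant under rotation by $2\pi/3$ and its spectral density is a constant multiple of $1+\psi$, where
\[
\psi\ge0,\qquad \|\psi\|_{L^q}\le\eps .
\]
\end{definition}

Let $F$ be the extension of $f$ that is affine on each triangle of $\T$. Its nodal domains correspond to the clusters of the colouring $\sigma=\operatorname{sgn}f$. When $\psi=0$ this colouring is critical Bernoulli percolation, whose law we denote by $\Pb_0$.

A \emph{quad} $Q$ is a Jordan domain with four boundary points $a,b,c,d$ in cyclic order. Let $\Cross(Q)$ be the event that a path in $\{F>0\}\cap\overline Q$ joins the arcs $ab$ and $cd$. Map $Q$ conformally onto an equilateral triangle of side one, with $a,b,c$ sent to the vertices. We write $\pi(Q)$ for the length of the image of $cd$.

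\begin{theorem}\label{thm:cardy}
For every $q>4$ there is $\eps>0$ with the following property. Let $f$ be $(q,\eps)$-weakly correlated and let $Q_1,\dots,Q_k$ be quads. As $R\to\infty$, the total variation distance between the joint laws of $\Cross(RQ_1),\dots,\Cross(RQ_k)$ under $\Pb$ and under $\Pb_0$ tends to zero, uniformly in $f$. In particular, for every quad $Q$,
\begin{equation}\label{eq:cardy}
\Pb(\Cross(RQ))\longrightarrow\pi(Q).
\end{equation}
\end{theorem}

A covariance of order $|x|^{-a}$, with $a<2$, corresponds to a spectral singularity $|\xi|^{a-2}$. This lies in $L^q$ for some $q>4$ exactly when $a>3/2$. Theorem \ref{thm:cardy} thus reaches Weinrib's threshold. It also covers oscillating covariances that are not $O(|x|^{-a})$ for any $a>0$, since $\psi$ may be any small bounded nonnegative function with the required symmetry. The exponent $4$ is optimal in the following sense.

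\begin{proposition}\label{prop:sharp}
If $1\le q<4$ and $\eps>0$, the convergence \eqref{eq:cardy} does not hold uniformly over $(q,\eps)$-weakly correlated fields.
\end{proposition}

\subsection{The tails of the connectivity and volume distributions}

Our second result is the tail form of \eqref{eq:fisher}; note that $96/91=187/91-1$.

\begin{theorem}\label{thm:fisher}
Let $f$ be as in Theorem \ref{thm:cardy}. Almost surely all nodal domains of $F$ are bounded. The limits $\mu_\Gamma$ and $\Psi$ exist, $\sum_kk\,\mu_\Gamma(k)=2$, and, as $k,t\to\infty$,
\[
\sum_{j\ge k}\mu_\Gamma(j)=k^{-96/91+o(1)},\qquad 1-\Psi(t)=t^{-96/91+o(1)}.
\]
\end{theorem}

These theorems fall short of the full Bogomolny--Schmit conjecture in two ways. They concern fields on a lattice, and the smallness assumption prevents us from sending the mesh to zero. They also exclude the planar monochromatic wave, whose spectral measure is singular.

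\section{Outline of the paper}

\subsection{Applications}

A smooth field becomes weakly correlated when it is sampled on a coarse enough lattice.

\begin{proposition}\label{prop:sample}
Let $F_0$ be a continuous centred stationary Gaussian field on $\R^2$ with a radial spectral density $\varrho$. Suppose that $\varrho$ is continuous almost everywhere, lies in $L^q$ for some $q\in(4,\infty)$, and is $O(|\xi|^{-3})$ at infinity. Then Theorems \ref{thm:cardy} and \ref{thm:fisher} apply to $(F_0(Lx))_{x\in\T}$ for every sufficiently large $L$.
\end{proposition}

\subsubsection{Band-limited waves}
Here $\varrho$ is constant on $\{\alpha\le|\xi|\le1\}$ and zero elsewhere. These are the motivating examples of \cite{SaWi,BMW}. Their covariance oscillates and has order $|x|^{-3/2}$. Proposition \ref{prop:sample} applies for every $\alpha<1$, so the band can be arbitrarily thin.

\subsubsection{Cauchy fields}
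The covariance $(1+|x|^2)^{-a/2}$ is covered for every $a>3/2$.

\subsubsection{Sections of monochromatic waves}
The restriction to a plane of the monochromatic wave in $\R^d$, $d\ge3$, has density proportional to $(1-|\xi|^2)^{(d-4)/2}$ on the unit disc. It is covered for every $d\ge4$.

\subsection{Outline of the proofs of the main results}

Let $\Lambda_n(x)$ be the ball of radius $n$ for the graph distance on $\T$, and let $\Lambda_n=\Lambda_n(0)$. Radii are rounded to integers without comment.

A \emph{crossing cluster} of an annulus or half-annulus is a cluster of the restricted colouring that meets both the inner and the outer boundary. Let $\A_j(x;s,n)$ be the event that the annulus of radii $s\le n$ about $x$ has at least $j$ crossing clusters. Let $\A_3^+(x;s,n)$ be the event that there are at least three in the half-annulus cut out by a given lattice line through $x$.

We use the RSW, FKG and BK inequalities, Smirnov's theorem \cite{Sm}, and the arm exponents \cite{LSW,SmWe,No}. The last state that, for every $\delta>0$,
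\begin{equation}\label{eq:exponents}
c_\delta(s/n)^{\alpha+\delta}\le\Pb_0(\A_1)\le C_\delta(s/n)^{\alpha-\delta}
\end{equation}
with $\alpha=5/48$, and that the upper bound holds for $\A_4$, $\A_6$, $\A_3^+$ with $\alpha=5/4$, $35/12$, $2$ respectively.

\smallskip
\noindent\textbf{Step 1.} We show that in Bernoulli percolation the effect of a symmetric local defect decays faster than the inverse square of the distance. The \emph{link pattern} of a ball consists of the colours of its boundary sites and their partition into clusters of the ball.

\begin{proposition}\label{prop:defect}
There are $c_0,C_1>0$ such that the following holds for every $M\ge1$, all $r\ge r_0(M)$ and $r\le n\le Mr$. Let $h$ be a real function of the colours in $\Lambda_r$, with $\E_0h=0$, that is invariant under $\sigma\mapsto-\sigma$ and under rotation by $2\pi/3$. If $G$ is a function of the link pattern of $\Lambda_n$ and $|G|\le1$, then
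\[
|\E_0[hG]|\le C_1(r/n)^{2+c_0}\,\E_0|h| .
\]
\end{proposition}

The proof, in \S\ref{s:defect}, uses the loop representation of Khristoforov and Smirnov \cite{KS}. We extend the effect of $h$ on a crossing probability holomorphically in several marked points, in two ways. One extension uses the observable of Khristoforov, Skopenkov and Smirnov \cite{KSS}. The other uses a Schwarz--Christoffel integral along an interface.

\smallskip
\noindent\textbf{Step 2.} After rescaling we may write $f=W+g$, where the $W_x$ are independent standard Gaussians and $g$ is an independent field with spectral density $\psi$. We call $g$ the \emph{environment}. Given $g$ the colours are independent, and we write $\Pb^g,\E^g$ for their law and expectation.

\begin{definition}[States and tests]\label{def:test}
A \emph{marked polygon at scale $n$} is a polygon $V$, possibly with a hole, whose sides lie on lattice lines and whose non-adjacent sides are at least $10n$ apart. Angles $\pi$ are allowed. It comes with two unions of sides $I$ and $J$ that do not touch.

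Fix at most $N$ marked polygons, each with at most $N$ sides. The \emph{state} of a ball $B$ consists of its link pattern and, for each polygon, the partition of $\partial B\cap V$ into clusters of $B\cap V$, with a record of which of these clusters meet $I$ and which meet $J$.

Let $\diam U\le Nn$. A function $G$ of finitely many colours, with $|G|\le1$, is a \emph{test on $U$ at scale $n$} if, for each $x$ within distance $n$ of $U$, it depends on the colours in $\Lambda_n(x)$ only through the state of that ball.
\end{definition}

The main examples are events determined by the numbers of positive and of negative clusters of each $V$ that meet both $I$ and $J$. These include crossing events and the arm events above.

\begin{proposition}\label{prop:compare}
For every $q>4$ there are $\eps,\eta>0$ such that the following holds for all $(q,\eps)$-weakly correlated fields. If $G$ is a test on $U$ at scale $n$ that depends only on the colours in $U$, then
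\[
\Pb\big(|\E^gG-\E_0G|>Cn^{-\eta}\big)\le C\exp(-n^{\eta}),
\]
where $C$ depends only on $q$ and $N$.
\end{proposition}

This is proved in \S\ref{s:compare} by removing the correlations one scale at a time. At scale $\ell$, each site has influence about $\ell^{-5/4}$. The vector of influences is therefore small in $\ell^{p'}$ when $p'>8/5$. By the Hausdorff--Young inequality, this is exactly the norm that controls the covariance form when $q>4$. So the correlations at scale $\ell$ act as a weak symmetric defect of size $\ell$, and Step~1 shows that such defects do not accumulate.

The stability of arm events under small perturbations goes back to Kesten \cite{Ke}. Concentration of conditional crossing probabilities through small influences appears in \cite{AGMT}.

\smallskip
\noindent\textbf{Step 3.} In \S\ref{s:final} we deduce the theorems from Proposition \ref{prop:compare}, and prove Propositions \ref{prop:sharp} and \ref{prop:sample}.

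\section{Analysis of a symmetric defect}\label{s:defect}

In this section all colourings are Bernoulli, $\E|h|=1$, and $c,C$ are absolute constants.

\subsection{Proof of Proposition \ref{prop:defect}}

Identify each site with its hexagonal cell. Let $D$ be a simply connected union of cells with $\Lambda_s\subseteq D\subseteq\Lambda_{Mr}$ and $s\ge4r$. A \emph{node} is a midpoint of an edge of $D$ or a vertex of degree two.

Fix four distinct nodes outside $\Lambda_{2r+2}$, called \emph{disorders}. Let $\omega$ be uniform among the sets of half-edges that have odd degree exactly at the disorders. It consists of disjoint loops and two \emph{strands} that link the disorders in pairs. If $\omega_0$ is any one such set, then $\omega$ has the law of $\omega_0\oplus\partial\sigma$, where $\partial\sigma$ is the boundary of the positive cells of a Bernoulli colouring of $D$ \cite{KS}.

We may take $\omega_0$ to avoid $\Lambda_{2r}$. Being even, $h$ is a function of the edges of $\omega$ between cells of $\Lambda_r$. Let $\omega'$ be obtained by resampling the colours in $\Lambda_r$. It is independent of $h$, so for any observable $X$,
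\begin{equation}\label{eq:osc}
\E[hX]=\E\big[h\,(X(\omega)-X(\omega'))\big],\qquad |\E[hX]|\le\E[\operatorname{osc}X].
\end{equation}
Here $\operatorname{osc}X$ is the oscillation of $X$ over the colourings of $\Lambda_r$.

\begin{lemma}\label{lem:quad}
Let the disorders $b_1,\dots,b_4$ lie on $\partial D$ in counterclockwise order. As $r\to\infty$ with $M$ fixed, uniformly in the other data,
\[
\big|\E[h\one\{b_1\text{ is linked to }b_2\}]\big|\le C(r/s)^{2+c}+o(1).
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:defect} assuming Lemma \ref{lem:quad}]
Reveal the colours on $\partial\Lambda_n$. For $s=n/2,n/4,\dots$ in turn, follow each interface that starts on $\partial\Lambda_n$, revealing the cells along it, until it returns to $\partial\Lambda_n$ or is about to reveal a cell of $\Lambda_s$. Stop at the first $s$ for which at most four explorations are unfinished, and give up if $s<4r$. This procedure is independent of $h$.

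If fewer than four are unfinished, the link pattern is determined and the contribution to $\E[hG]$ is zero. If exactly four are unfinished, let $D$ be the component of the unrevealed cells that contains $\Lambda_s$. It is simply connected, and the colour of its revealed neighbours changes exactly at the four tips. (This is the construction of faces in \cite{GPS}.) Then $G$ is an affine function, with slope at most $2$, of the indicator in Lemma \ref{lem:quad}.

Failing to stop at radius $2s$ forces six arms, which by \eqref{eq:exponents} has probability at most $C(s/n)^{5/2}$. Hence
\[
|\E[hG]|\le C\sum_{s}(s/n)^{5/2}(r/s)^{2+c}+C(r/n)^{5/2}+o(1).
\]
This gives the result with $c_0=\min(c,1/4)$.
\end{proof}

\subsection{Two observables}

It suffices to prove Lemma \ref{lem:quad} along a subsequence of an arbitrary sequence of data with $r\to\infty$. Take $s$ maximal. Let $\phi$ map $D$ conformally onto the unit disc $\D$, with $\phi(0)=0$ and $\phi(b_4)=1$. We may assume that $\phi(r\,\cdot)$ converges to a conformal map $\varphi$.

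By Koebe's theorems, $\rho=|\varphi'(0)|$ is comparable to $r/s$. We may assume that $\rho$ is smaller than a suitable absolute constant. Then
\begin{equation}\label{eq:koebe}
\varphi(z)=\varphi'(0)z(1+O(\rho)),\qquad |z|\le10 .
\end{equation}
Identify nodes and strands with their images under $\phi$. By Beurling's estimate, the images of the cells have uniformly vanishing diameter.

Keep one disorder at $1$ and place the others at $u_1,u_2,u_3$. Put
\[
\Delta=\prod_{j<k}(u_j-u_k),\qquad \Omega=\prod_{k=1}^3(1-u_k/\zeta)^{-2/3}\,\frac{d\zeta}{\zeta^2}.
\]
Let $X_1$ be the integral of $\Omega$ along the real axis from $\infty$ to $1$, and then along the strand that starts at $1$. We begin with the principal branch and continue it along the path.

When $|u_3|=1$ we also define, following \cite{KSS},
\[
X_2=\begin{cases}1&\text{if $u_1$ is linked to $1$},\\ -1&\text{if $u_1$ is linked to $u_3$},\\ \pm i\sqrt3&\text{if $u_1$ is linked to $u_2$}.\end{cases}
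\]
In the last case the sign is $+$ if the strand from $1$ to $u_3$ leaves $u_1,u_2$ on the same side as the counterclockwise arc from $1$ to $u_3$. Set $Y_j=\E[hX_j]$.

\begin{lemma}\label{lem:limits}
Along a subsequence, $Y_1$ and $Y_2$ converge locally uniformly to continuous functions of distinct points $u_k\ne1$ with $3\rho<|u_k|\le1$ (and $|u_3|=1$ for $Y_2$). The limits have the following properties.
\begin{enumerate}[(a)]
\item $Y_1$ is holomorphic in each variable, while $Y_2$ is holomorphic in $u_1$ and antiholomorphic in $u_2$. This holds wherever the other variables are placed.
\item $|Y_1|\le C|\Delta|^{-1/3}$ and $|Y_2|\le C$.
\item $|Y_1|\le C\rho^c|\Delta|^{-1/3}$ if $|u_1|=4\rho$ and $|u_2|=|u_3|=1$. Also $|Y_2|\le C\rho^c$ if $|u_1|=4\rho$ and $|u_2|=5\rho$.
\item If $|z_k|=3+k$ for $k=1,2,3$, then $Y_1(\varphi(\tau z))=\tau^{-1}Y_1(\varphi(z))+O(\rho^{c-1})$, where $\varphi$ acts on each coordinate.
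\end{enumerate}
Moreover, if two of the points $\phi(b_k)$ have the same limit, the expectation in Lemma \ref{lem:quad} tends to zero.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:quad} assuming Lemma \ref{lem:limits}]
Let $u_k=e^{i\theta_k}$ with $\theta_k\in(0,2\pi)$. Let $T(\theta)$ be the limit of $\E[h\one_E]$, where $E$ is the event that the two points with the smallest angles are linked. The function $T$ is real and symmetric, and we must show that $|T|\le C\rho^{2+c}$. Define
\[
\Xi=\frac{T}{|\Delta|^{1/3}\prod_k|1-u_k|^{1/3}},\qquad \widehat\Xi(m)=\int\Xi\,e^{-im\cdot\theta}\frac{d\theta}{(2\pi)^3},\quad m\in(\Z+\tfrac12)^3 .
\]
The function $\Xi$ is integrable, and continuous where the points are distinct. So it suffices to show that $\sum_m|\widehat\Xi(m)|\le C\rho^{2+c}$. Note that $\widehat\Xi$ is symmetric and that $\widehat\Xi(-m)=\overline{\widehat\Xi(m)}$.

\smallskip
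\emph{Boundary values.} We use
\begin{equation}\label{eq:arg}
\arg(1-e^{i\alpha})=\tfrac12\alpha-\tfrac\pi2\operatorname{sgn}\alpha,\qquad 0<|\alpha|<2\pi .
\end{equation}
Only two pairings are possible. Their values of $X_1$ differ by the integral of $\Omega$ along the arc that joins the two neighbours of $1$ through $1$. Let $\Theta=\theta_1+\theta_2+\theta_3$. By \eqref{eq:arg}, on this arc $\Omega$ is a positive multiple of $-ie^{-i\Theta/3}dt$, where $\zeta=e^{it}$. The integral has modulus $c_\triangle|\Delta|^{-1/3}$ for an absolute constant $c_\triangle>0$, by the Möbius invariance recalled below. As $\E h=0$, we obtain $Y_1=ic_\triangle|\Delta|^{-1/3}e^{-i\Theta/3}T$. Hence
\begin{equation}\label{eq:P1}
P_1:=Y_1\prod_k(1-u_k)^{-1/3}=-c_\triangle\,\Xi\,e^{-i\Theta/2}\qquad\text{when all }|u_k|=1 .
\end{equation}

Similarly $Y_2=2e^{i\alpha}T$, where $\alpha$ depends on the increasing order of the angles:
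\[
\begin{array}{c|cccccc}
\text{order}&123&213&132&231&312&321\\\hline
\alpha&2\pi/3&\pi/3&\pi&0&2\pi/3&\pi/3
\end{array}
\]
That is, $\alpha=\frac\pi2-\frac\pi6(s_{12}+s_{13}-s_{23})$ with $s_{jk}=\operatorname{sgn}(\theta_j-\theta_k)$. Using principal branches, put
\[
\Pi=(1-u_1\bar u_2)^{1/3}(1-u_1\bar u_3)^{1/3}(1-u_1)^{1/3}(1-\bar u_2u_3)^{1/3}(1-\bar u_2)^{1/3}.
\]
By \eqref{eq:arg}, $\arg\Pi=\frac12(\theta_1-\theta_2)-\frac\pi6(s_{12}+s_{13}-s_{23})$. Hence
\begin{equation}\label{eq:P2}
P_2:=Y_2/\Pi=2i\,|1-u_3|^{1/3}\,\Xi\,e^{-i(\theta_1-\theta_2)/2}\qquad\text{when all }|u_k|=1 .
\end{equation}

The functions $P_1,P_2$ inherit property (a). By (b), their boundary singularities in each variable have order at most $1/3$. We may therefore shrink the circles of integration one at a time, starting with $u_1$ and keeping $|u_1|<|u_2|<|u_3|$ for the variables that have been moved.

\smallskip
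\emph{Modes with some $|m_k|\ge3/2$.} By symmetry assume that $m_1\le-3/2$. By \eqref{eq:P1}, $\widehat\Xi(m)$ is a constant multiple of the coefficient of $\prod u_k^{m_k-1/2}$ in $P_1$. Move $u_1$ to radius $4\rho$ and use (c). This gives $|\widehat\Xi(m)|\le C\rho^c(4\rho)^{|m_1|+1/2}$. Applied to the largest $|m_k|$, this shows that these modes contribute at most $C\rho^{2+c}$ in total.

\smallskip
\emph{Modes with $m_1=-1/2$ and $m_2=1/2$.} By \eqref{eq:P2}, the mean of $\Xi e^{i(\theta_1-\theta_2)/2}$ over $\theta_1,\theta_2$ is $(2i)^{-1}|1-u_3|^{-1/3}$ times the mean of $u_1\bar u_2P_2$. The latter mean is unchanged when $u_1,u_2$ move to radii $4\rho,5\rho$. By (c) it is $O(\rho^{2+c})$. Integrating over $\theta_3$ bounds $\widehat\Xi(m)$. By symmetry this covers all $m\in\{\pm\frac12\}^3$ with mixed signs.

\smallskip
\emph{The mode $m=-(\frac12,\frac12,\frac12)$ and its negative.} Here $\widehat\Xi(m)$ is a constant multiple of $\oint\!\oint\!\oint P_1\,du$. Move the contours to the images under $\varphi$ of the circles $|z_k|=3+k$, where $|Y_1|\le C/\rho$. By \eqref{eq:koebe} the integral equals
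\[
\varphi'(0)^3\mathcal I+O(\rho^3),\qquad \mathcal I=\oint\!\oint\!\oint Y_1(\varphi(z))\,dz .
\]
Substituting $z\mapsto\tau z$ and using (d) gives $\mathcal I=\tau^2\mathcal I+O(\rho^{c-1})$. Thus $\mathcal I=O(\rho^{c-1})$, and $\widehat\Xi(m)=O(\rho^{2+c})$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:limits}}

\subsubsection*{The integral $X_1$}
The form $\Omega$ is regular at infinity and singular only at the $u_k$. The complement in the sphere of the strand that does not end at $1$ is a disc with one singular point. So $X_1$ is the integral to that point along any path in the disc. Consequently \emph{either strand determines $X_1$}.

The form $\Delta^{1/3}\Omega$ is Möbius invariant up to a cube root of unity. Its integral along a path between two of the $u_k$ is therefore unchanged when the points and the path are deformed. This has three consequences.

First, $\Delta^{1/3}(X_1(\omega)-X_1(\omega'))$ is invariant under deformation. Second, the integral of $\Omega$ along any simple arc that joins two of the $u_k$ and avoids the third has modulus $c_\triangle|\Delta|^{-1/3}$. Third, suppose that three disjoint arcs leave $u_1$ and lead, in counterclockwise order, to $\infty,u_2,u_3$. Then the integrals along them from $\infty$ to $u_1,u_3,u_2$ form a positively oriented equilateral triangle. To see this, deform to $(u_1,u_2,u_3)=(1,\tau,\tau^2)$, where the primitive of $\Omega$ maps the exterior of $\D$ conformally onto such a triangle.

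\subsubsection*{Proof of (b)}
A \emph{crossing} of an annulus is an arc of $\omega$ in it that joins its two boundaries. Let $N_*$ be the number of crossings of $\Lambda_{2r}\setminus\Lambda_{r+1}$. It has uniform exponential tails, by RSW and BK.

Recolouring $\Lambda_r$ affects the strands only through the planar pairing of these crossings. Any two planar pairings are connected by at most $N_*$ moves, each of which reconnects two chords bordering a common face. If the two chords lie on different strands, $X_1$ changes by the integral along a simple arc between two of the $u_k$. Otherwise one strand is untouched and $X_1$ does not change. Hence
\begin{equation}\label{eq:oscX}
\operatorname{osc}X_1\le c_\triangle N_*|\Delta|^{-1/3},
\end{equation}
and (b) follows from \eqref{eq:osc}.

\subsubsection*{Two crossings are unlikely}
Consider a lattice annulus in $D$, with radii $a<b$, that contains no disorder. We claim that it has two or more crossings with probability at most $C(a/b)^c$.

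If it surrounds an even number of disorders, we may take $\omega_0$ to avoid it, and the claim is RSW. Otherwise the number of crossings is odd. Explore the arcs from the outer boundary in cyclic order until one crosses. The annulus cut along this crossing is simply connected. So the rest of $\omega$ in it is given by a Bernoulli colouring of the unrevealed cells. Between two further crossings there is a monochromatic crossing made of unrevealed cells, and RSW applies again.

We also need a version up to the boundary. Let $\zeta\in\overline\D$, and fix a small $\delta>0$. Suppose that $\{\delta'<|u-\zeta|<\delta\}$ contains no disorder. Then the probability that it has two crossings tends to zero as $\delta'\to0$, uniformly for large $r$.

For $\zeta\in\D$ this follows from the claim. For $\zeta\in\partial\D$, choose $\omega_0$ to use only boundary edges of $D$ in this region. Two consecutive crossings then enclose a monochromatic crossing of cells of $D$. By Wolff's length--area lemma \cite{Po}, that crossing meets a fixed crosscut of $D$ of length at most $CMr/\sqrt{\log(1/\delta')}$. By Beurling's estimate its diameter in $D$ is at least $c\delta^2r$. RSW gives the assertion.

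The same argument proves the last statement of the lemma. Indeed, the pairing of the $b_k$ depends on $\Lambda_r$ only if the arcs from all four of them reach $\Lambda_{r+1}$. Two nearby $b_k$ then produce a monochromatic crossing as above.

\subsubsection*{Compactness}
Move one disorder within distance $\delta'/2$ of $\zeta$, coupling the two configurations by symmetric difference with a path within distance $\delta'$ of $\zeta$. Suppose that the region above has only one crossing. Then one strand is unchanged, and the other changes only within distance $\delta$ of $\zeta$. The same holds for $\omega'$. Neither $X_2$ nor $\Delta^{1/3}(X_1(\omega)-X_1(\omega'))$ changes.

The complementary event does not involve $\Lambda_r$. By \eqref{eq:oscX} and Cauchy--Schwarz its contribution is small. Thus $Y_1,Y_2$ are asymptotically equicontinuous, and they converge along a subsequence.

\subsubsection*{Proof of (a)}
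We use the grouping into triples of \cite{KS}. Let $v$ be an interior vertex and let $z_0,z_1,z_2$ be the adjacent midpoints, in counterclockwise order. Take a uniform configuration in which the disorder $u_1$ is replaced by $v$. Switching the half-edge $vz_k$ gives a uniform configuration with $u_1=z_k$, and does not change $h$.

If the strand not containing $v$ is the same in the three configurations, then $X_2$ takes one value on them, and so does the continuation of $X_1$ to $u_1=v$. Otherwise three disjoint arms join $v$ to the other disorders, and $z_k$ is linked to the end of the $k$-th arm. The three values of $X_1$, continued to $u_1=v$, then form a positively oriented equilateral triangle, by the third consequence above. So do the values of $X_2$, which up to a cyclic shift are $(1,-1,-i\sqrt3)$ or $(1,i\sqrt3,-1)$.

In all cases the values, weighted by $\tau^k$, sum to zero. By \eqref{eq:osc} and invariance under deformation,
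\[
\sum_k\tau^k(\Delta^{1/3}Y_1)(z_k)=0,\qquad\sum_k\tau^kY_2(z_k)=0,
\]
for any local branch of $\Delta^{1/3}$. These identities say that the discrete contour integrals around the triangles of $\T$ vanish. By Morera's theorem the limits are holomorphic in $u_1$.

The function $Y_1$ is symmetric. Exchanging $u_1$ and $u_2$ replaces $X_2$ by $-\overline{X_2}$, so $Y_2$ is antiholomorphic in $u_2$.

\subsubsection*{Proof of (c) and (d)}
Let $\mathcal G$ be the event that $\Lambda_{s/2}\setminus\Lambda_{10r}$ has at most one crossing. Its complement has probability at most $C\rho^c$. By \eqref{eq:oscX}, that complement contributes $O(\rho^{c/2}|\Delta|^{-1/3})$ to $Y_1$ and $O(\rho^c)$ to $Y_2$.

In both cases of (c), on $\mathcal G$ one strand joins two boundary disorders without approaching $\Lambda_r$. This strand determines the observable, whose oscillation is then zero. This proves (c), after decreasing $c$.

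In (d), the disorders $u_k$ are the images of nodes near $rz_k$. On $\mathcal G$ the strand that joins two of them stays in $\Lambda_{s/2}$. Let $X^\circ$ be the integral $X_1$ computed from this strand in the coordinate $z$ in place of $\phi(rz)$, and put
\[
Y^\circ(z)=\E\big[h\,(X^\circ(\omega)-X^\circ(\omega'))\one_{\mathcal G}\big].
\]
Deform $\phi$ to its linear part through the maps $\phi(t\,\cdot)/t$. Invariance under deformation and \eqref{eq:koebe} give, for large $r$,
\[
r\phi'(0)\,Y_1=Y^\circ(z)+O(\rho^{c}).
\]
The law of $\omega$ inside $\Lambda_{s/2}$ depends only on the three disorders there, and not on $D$. Also $h$ is invariant under rotation by $2\pi/3$, and $\Omega$ is homogeneous of degree $-1$. Hence $Y^\circ(\tau z)=\tau^{-1}Y^\circ(z)$, which proves (d).\qed

\section{Comparison with Bernoulli percolation}\label{s:compare}

In this section we prove Proposition \ref{prop:compare}. We may assume that $q<\infty$. Primes on exponents denote conjugate exponents.

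Put $p=2q/(q-1)<8/3$ and fix $p_1\in(p,8/3)$, so that $1<2/p_1'<5/4$. Choose $\lambda<5/4$ and $\beta>0$ with
\[
\lambda\ge 2/p_1'+3\beta,\qquad 2\beta<\min(c_0,5/48).
\]
In particular $\lambda\ge1+3\beta$. We shall fix, in this order, a small $\eta\le\beta/50$, a large $M$, a large $R_0$ and a small $\eps\le1/4$. Constants $C$ may depend on $q,\eta,M,N$, but not on $R_0$, $\eps$ or $\psi$.

\subsection{Interpolating environments}

For a matrix $\Sigma$ indexed by $\T$, let $\|\Sigma\|$ be its norm from $\ell^{p'}$ to $\ell^p$. Let $K$ be the covariance of $g$. By the Hölder and Hausdorff--Young inequalities,
\begin{equation}\label{eq:HY}
\|K\|\le\|\psi\|_{L^q}\le\eps .
\end{equation}
This is the only consequence of the $L^q$ hypothesis that we use.

For dyadic $\ell$, let $\kappa_\ell$ be the function $(\ell-\operatorname{dist}(0,\cdot))_+$ normalised in $\ell^2$, and let $\chi_\ell=\kappa_\ell*\kappa_\ell$. Then $\chi_1=\one_{\{0\}}$, and $\chi_\ell$ is the Fourier transform of a probability measure with first absolute moment $O(1/\ell)$. Let $K_\ell(x,y)=K(x,y)\chi_\ell(x-y)$.

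The matrix $K_\ell$ is an average of conjugates of $K$ by the multipliers $e^{i\langle\xi,x-x_0\rangle}$. These multipliers are $1+O(s|\xi|)$ on a set $B\ni x_0$ of diameter $s$. Hence
\begin{equation}\label{eq:diag}
\|K_\ell\|\le\eps,\qquad \|\one_B(K_\ell-K_{\ell/2})\one_B\|\le Cs/\ell .
\end{equation}

For $u=j+t$, with $j\in\Z_{\ge0}$ and $t\in[0,1)$, put $\ell=\ell(u)=2^{j+1}$ and
\[
g^u(x)=\sum_z\Big(\sqrt{1-t}\,\kappa_{\ell/2}(x-z)g_z(x)+\sqrt t\,\kappa_\ell(x-z)g_z'(x)\Big),
\]
where the $g_z,g'_z$ are independent copies of $g$. The covariance of $g^u$ is $(1-t)K_{\ell/2}+tK_\ell$. Put $g^\infty=g$. We call $(W_z,g_z,g'_z)$ the \emph{noise at $z$}. With environment $g^u$, the colour of $x$ is a function of the noise in $\Lambda_\ell(x)$. With environment $g^0$, the colouring is Bernoulli.

\begin{definition}[Admissible environments]
Let $S$ be an annulus $\Lambda_b\setminus\Lambda_a$, possibly empty. An \emph{admissible} environment equals $g^{u'}$ outside $S$, and equals $tg^{u'}+\sqrt{1-t^2}\,\tilde g^{u}$ on $S$. Here $\tilde g$ is built from independent copies, $t\in[0,1]$, and $t=0$ unless $u=u'$.
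\end{definition}

From now on $g$ denotes any such environment. Its covariance has norm at most $4\eps\le1$. We can turn it into one with a Bernoulli colouring by first decreasing $t$ to $0$, and then decreasing $u$ and $u'$ to $0$. Along these moves the variances are constant. Gaussian interpolation therefore gives, with $\dot K$ the derivative of the covariance and $\partial_x=\partial/\partial g_x$,
\begin{equation}\label{eq:interp}
(\E G)^{\displaystyle\cdot}=\frac12\sum_{x\ne y}\dot K(x,y)\,\E[\partial_x\partial_y\E^gG],\qquad
\partial_x\partial_y\E^gG=\Phi'(g_x)\Phi'(g_y)\,\E^g[\nabla_x\nabla_yG].
\end{equation}
Here $\Phi$ is the standard normal distribution function, and $\nabla_xG$ is the difference between the values of $G$ with $\sigma_x=1$ and with $\sigma_x=-1$.

When $u$ varies we write the derivative as $\sum_z\Oc_z[G]$, where
\begin{equation}\label{eq:O}
\Oc_z[G]=\frac1{2|\Lambda_\ell|}\sum_{x\in\Lambda_\ell(z)}\sum_{y}\dot K(x,y)\,\E[\partial_x\partial_y\E^gG].
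\end{equation}
For the stationary environment $g^u$ we have $\dot K=K_\ell-K_{\ell/2}$. In that case $\Oc_0$ is a signed measure of total mass zero. It is invariant under the change of sign of colours and noise, and under rotation by $2\pi/3$. For $m\ge100\ell$ define
\[
a(u,m)=\sup_G|\Oc_0[G]|,
\]
the supremum being over functions $|G|\le1$ of the link pattern of $\Lambda_m$ and of the noise outside $\Lambda_{m/2}$.

\subsection{Estimates in a fixed environment}

\begin{definition}[Good annuli]
The annulus of radii $s,Ms$ about $x$ is \emph{$\theta$-good} for $g$ if
\[
\Pb^g(\A_1(x;s,Ms))\le\theta(2M)^{-2\beta},
\]
and $\A_4(x;s,Ms)$ and the six events $\A_3^+(x;s,Ms)$ each have $\Pb^g$-probability at most $\theta(2M)^{-\lambda}$. Given a test on $U$ at scale $n$, we call $g$ \emph{$\theta$-regular} if all such annuli with $n^\eta\le s\le n/M$, centred within distance $2n$ of $U$, are $\theta$-good.
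\end{definition}

By \eqref{eq:exponents} we may take $M$ so large that every annulus is $\frac14$-good for $g=0$.

Fix a test on $U$ at scale $n$. All the sites $x$ considered below are within distance $n$ of $U$. For $1\le d\le m\le n$, let $\Pc_m(x,d)$ be the event that some recolouring of $\Lambda_d(x)$ changes the state of $\Lambda_m(x)$. It depends only on the colours outside $\Lambda_d(x)$. Let $e$ be the distance from $x$ to the nearest corner of a polygon, truncated to lie in $[d,m]$, and put
\[
w_m(x,d)=(d/e)^\lambda(e/m)^{2\beta}.
\]
For $d>m$ we let $\Pc_m(x,d)$ be the sure event and put $w_m(x,d)=1$.

\begin{lemma}\label{lem:pivotal}
If $g$ is $1$-regular, then $\Pb^g(\Pc_m(x,d))\le Cn^{2\eta}w_m(x,d)$. Consequently, on any set of diameter $O(m)$,
\begin{equation}\label{eq:influence}
\big\|\,x\mapsto\Pb^g(\Pc_m(x,1))\,\big\|_{\ell^{p_1'}}\le Cn^{2\eta}m^{-2\beta}.
\end{equation}
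Only annuli of outer radius at most $m$ are used.
\end{lemma}

\begin{proof}
A change of the link pattern requires $\A_4(x;2d,m/2)$. Now consider the part of the state that belongs to one polygon $V$. Let $d'$ and $e'$ be the distances from $x$ to $\partial V$ and to the corners of $V$, truncated to $[d,m]$. Let $x'$ be a nearest point of $\partial V$. A change requires
\[
\A_4(x;2d,d'/2)\cap\A_3^+(x';4d',e'/10)\cap\A_1(x;2e',m),
\]
where an event is omitted if its radii are in the wrong order.

Indeed, if the first annulus has at most one crossing cluster of each colour, then no connection outside it can change. If the half-annulus has at most two crossing clusters, they have different colours and each touches the side of $V$. So neither the connections nor the contacts with $I$ and $J$ can change. Finally, some cluster must reach the boundary of $\Lambda_m(x)$.

The three events involve disjoint sets of sites. We multiply the bounds for good annuli whose inner radii increase by factors of $2M$, losing at most $n^{2\eta}$ from the radii below $n^\eta$. This gives the first claim, since $e'\ge e$ and $\lambda>2\beta$. For \eqref{eq:influence}, sum over dyadic values of $e$ and use $\lambda\ge2/p_1'+3\beta$.
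\end{proof}

The next lemma contains the Harris criterion. It estimates the covariance between two regions through its operator norm, and so retains all cancellation between its entries.

\begin{lemma}\label{lem:pair}
Let $g$ be $1$-regular and $s\le n$. Let $B_1,B_2$ have diameter at most $2s$ and be at distance at least $10s$, or let them be distinct singletons with $s=1$. Let $x_0\in B_1$ and $d=\diam(B_1\cup B_2)+2s$. For every matrix $\Sigma$ supported on $B_1\times B_2$,
\[
\Big|\sum_{x,y}\Sigma(x,y)\,\partial_x\partial_y\E^gG\Big|\le Cn^{20\eta}\,\|\Sigma\|\,s^{-4\beta}\,w_n(x_0,d).
\]
\end{lemma}

\begin{proof}
The difference $\nabla_x\nabla_yG$ vanishes outside $\Pc=\Pc_n(x_0,d)$. If $s\le n^{3\eta}$, the claim follows from $\sum|\Sigma(x,y)|\le Cs^4\|\Sigma\|$ and Lemma \ref{lem:pivotal}.

Otherwise put $m=sn^{-\eta}$, and split each $B_i$ into $O(n^{2\eta})$ pieces of diameter at most $m$. Fix one piece $b_i\subseteq B_i$ for each $i$. Let $\hat b_i$ and $\tilde b_i$ be the balls of radii $4m$ and $s$ about a point of $b_i$.

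By the BK inequality and regularity, there is $k=k(\eta,\beta)$ such that, except with $\Pb^g$-probability $Cn^{-20}$, each annulus $\tilde b_i\setminus\hat b_i$ has at most $k$ disjoint monochromatic crossings. The exceptional event has a negligible contribution, because $w_n\ge n^{-2}$.

Condition on the colours outside $\hat b_1\cup\hat b_2$, and assume that we are in $\Pc$ and outside the exceptional event. The state of $\tilde b_i$ now depends only on how $\hat b_i$ joins the crossing clusters to each other and to the marked sides. So it takes at most $C$ values. The two states are independent, and $G$ is a function $G(\alpha_1,\alpha_2)$ of them. Therefore, for $x\in b_1$ and $y\in b_2$, the conditional version of $\partial_x\partial_y\E^gG$ equals
\[
\sum_{\alpha_1,\alpha_2}G(\alpha_1,\alpha_2)\,\nu_{\alpha_1}(x)\,\nu'_{\alpha_2}(y).
\]
Here $\nu_\alpha(x)$ is the derivative in $g_x$ of the conditional probability that $\tilde b_1$ has state $\alpha$, and $\nu'$ is defined in the same way for $\tilde b_2$.

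We have $|\nu_\alpha(x)|\le\Pb^g(\Pc_m(x,1))$, and likewise for $\nu'$. Since $p'\ge p_1'$, \eqref{eq:influence} shows that the pair $(b_1,b_2)$ contributes at most $C\|\Sigma\|n^{4\eta}m^{-4\beta}\,\Pb^g(\Pc)$. Summing over the $O(n^{4\eta})$ pairs completes the proof.
\end{proof}

\begin{lemma}\label{lem:stable}
Let $\eta$ be small enough in terms of $p,p_1,\beta$. Suppose that $G$ depends only on the colours in $U$, that $g$ is $\frac12$-regular, and that $\|v\|_{\ell^p}\le n^\eta$. Then
\[
|\E^{g+v}G-\E^gG|\le Cn^{-\eta}.
\]
\end{lemma}

\begin{proof}
We may assume that $n$ is large and that $v$ is supported in $U$. Let $A=5p_1/(p_1-p)$, let $H=\{|v|>n^{-A\eta}\}$, and let $v'=v\one_{H^c}$. Then
\[
\|v'\|_{\ell^{p_1}}\le n^{-4\eta},\qquad |H|\le n^{3(A+1)\eta}.
\]

We claim that $g+tv'$ is $1$-regular for all $t\in[0,1]$, and argue by induction on the inner radius $s$ of the annulus. Each of its arm events is a test at scale $s/20$. By \eqref{eq:influence} for the smaller annuli and Hölder's inequality, the derivative in $t$ of its probability is at most $Cn^{-4\eta}n^{2\eta}$. So a $\frac12$-good annulus stays $1$-good, which proves the claim. The same estimate gives $|\E^{g+v'}G-\E^gG|\le Cn^{-2\eta}$.

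It remains to recolour the sites of $H$, which we do one at a time. If $G$ changes at some step, then a monochromatic path runs from a neighbour of the recoloured site to distance $n$. Cut this path at its visits to $H$. One piece avoids $H$, starts next to $H$, and has diameter at least $n/(|H|+1)-2$. By regularity of $g+v'$, such a piece exists with probability at most $C|H|\,(n^\eta|H|/n)^{2\beta}$. This is at most $Cn^{-\eta}$ when $\eta$ is small.
\end{proof}

\subsection{Removing the correlations}

Let $\mathrm H(R)$ be the following pair of statements.
\begin{enumerate}[(H1)]
\item $a(u,m)\le m^{-2-2\beta}$ whenever $100\ell(u)\le m\le R$.
\item For every admissible environment, each annulus with $Ms\le R$ is $\frac12$-good with probability at least $1-\exp(-s^\eta)$.
\end{enumerate}

\begin{lemma}\label{lem:compare}
Assume $\mathrm H(n)$, and let $G$ be a test on $U$ at scale $n$.
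\begin{enumerate}[(a)]
\item Suppose that $G$ depends only on the colours in $U$. Then for every admissible environment, $|\E^gG-\E_0G|\le Cn^{-\eta}$ outside an event of probability $C\exp(-n^{2\eta}/4)$.
\item Suppose that the environment is $g^u$ with $\ell(u)\le n/10$, and that $U$ is an annulus about the origin. Condition on the noise at distance more than $10n$ from $U$, and allow $G$ to depend on that noise. Then replacing the colours in $U$ by independent fair ones changes the conditional mean of $G$ by at most $Cn^{-\beta/2}$.
\item If $u$ or $u'$ is being varied and its range parameter satisfies $\ell\le n$, then the terms of \eqref{eq:O} with $x,y$ within distance $n$ of $U$ sum to at most $Cn^{20\eta}\ell^{-2-3\beta}w_n(z,\ell)$ in absolute value.
\end{enumerate}
\end{lemma}

\begin{proof}
By (H2) and a union bound, every admissible environment is $\frac12$-regular except with probability $Cn^{-100}$. The exceptional event is negligible in all the sums below. In (b) we take $S=U$, and carry out only the first two moves. The conditioning there does not affect the law of the field within distance $5n$ of $U$, which is all that we use.

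Tile $\T$ by dyadic rhombi. For sites $x\ne y$, take the largest side $s\le n$ for which the rhombi containing them are at distance at least $10s$. If there is none, take the two singletons. This partitions the relevant pairs of sites into products $B_1\times B_2$ to which Lemma \ref{lem:pair} applies, with $\diam(B_1\cup B_2)\le Cs$.

\smallskip
\emph{Proof of (c).} The products of side $s$ near $z$ satisfy
\[
\sum w_n(x_0,s)\le C(\ell/s)^{2-\lambda}w_n(z,\ell).
\]
By \eqref{eq:diag}, $\dot K$ has norm at most $Cs/\ell$ on each of them. Hence the quantity in (c) is at most
\[
Cn^{20\eta}\ell^{-2}w_n(z,\ell)\sum_{s\le\ell}(s/\ell)^{\lambda-1}s^{-4\beta}\le Cn^{20\eta}\ell^{-2-3\beta}w_n(z,\ell).
\]

\emph{Decreasing $t$.} Here $\|\dot K\|\le C$, and $\dot K$ is supported on pairs with one site in $S$ and one outside. So the products of side $s$ that contribute lie within distance $Cs$ of $\partial S$. At most $Ce/s$ of them are at distance of order $e$ from the corners. The derivative is therefore at most
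\[
Cn^{20\eta}\sum_{s\le e\le n}s^{-4\beta}\,\frac es\Big(\frac se\Big)^\lambda\Big(\frac en\Big)^{2\beta}\le Cn^{20\eta-2\beta},
\]
where $s$ and $e$ run over dyadic values.

\smallskip
\emph{Decreasing $u$.} The argument for $u'$ is identical. If $\ell>n$, the computation in (c), applied to the whole of $U$, bounds the derivative by $Cn^{20\eta-3\beta}\,n/\ell$.

Suppose that $\ell\le n$. Consider the lines that contain the sides of $S$ and of the polygons. Let $d$ be the distance from $z$ to these lines, truncated to $[\ell,n]$. We claim that
\begin{equation}\label{eq:Obound}
|\Oc_z[G]|\le Cn^{20\eta}\,d^{-2-2\beta}\,w_n(z,d).
\end{equation}
For $d\le1000\ell$ this follows from (c).

For larger $d$, the term $\Oc_z[G]$ vanishes unless $z\in S$. In that case the environment near $z$ is the stationary field $\tilde g^u$, which is independent of the environment outside $S$. The differences $\nabla_x\nabla_yG$ in \eqref{eq:O} vanish outside $\Pc_n(z,d)$. Condition on the environment outside $S$ and on the noise outside $\Lambda_{d/2}(z)$. This determines $\Pc_n(z,d)$. It also leaves $G$ a function of the link pattern of $\Lambda_{d/4}(z)$ and of the noise outside $\Lambda_{d/8}(z)$. Thus
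\[
|\Oc_z[G]|\le a(u,d/4)\,\Pb(\Pc_n(z,d)),
\]
and \eqref{eq:Obound} follows from (H1) and Lemma \ref{lem:pivotal}.

At most $Cde$ relevant sites $z$ have given dyadic values of $d\le e$. Hence the derivative in $u$ is at most
\[
Cn^{20\eta}\sum_{d\le e\le n}de\,d^{-2-2\beta}(d/e)^{1+\beta}(e/n)^{2\beta}\le Cn^{20\eta-\beta}.
\]
Integrating over all the moves proves (b). In the setting of (a) it gives
\begin{equation}\label{eq:annealed}
|\E G-\E_0G|\le Cn^{-\beta/2}.
\end{equation}

\emph{Concentration.} Let $\mathsf m$ be a median of $\E^gG$. For large $n$, the $\frac12$-regular environments with $\E^gG\le\mathsf m$ have probability at least $1/4$, and so do those with $\E^gG\ge\mathsf m$. By Gaussian isoperimetry \cite{Le}, outside an event of probability $C\exp(-n^{2\eta}/4)$ the environment is within Cameron--Martin distance $n^\eta$ of both sets.

The covariance has norm at most one, so the Cameron--Martin norm dominates the $\ell^p$ norm. Lemma \ref{lem:stable} therefore gives $|\E^gG-\mathsf m|\le Cn^{-\eta}$ outside that event. Together with \eqref{eq:annealed} this proves (a).
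\end{proof}

\subsection{Proof of Proposition \ref{prop:compare}}

By Lemma \ref{lem:compare}(a), it suffices to prove $\mathrm H(R)$ for all $R$. In doing so we take $N=40M$.

For any fixed $R_0$, $\mathrm H(R_0)$ holds once $\eps$ is small. Indeed, the entries of all our covariance matrices are $O(\eps)$, and every annulus is $\frac14$-good for $g=0$. Now let $R>R_0$ and assume $\mathrm H(R-1)$.

\smallskip
\emph{Proof of (H2).} The arm events of an annulus with $Ms=R$ are tests at scale $s/20$. Lemma \ref{lem:compare}(a) shows that the annulus is $\frac12$-good with the required probability, provided that $R_0$ is large.

\smallskip
\emph{Proof of (H1).} Let $G$ be as in the definition of $a(u,R)$, and let $r=R/M$.

Suppose first that $r<100\ell$. Given the noise outside $\Lambda_{R/2}$, the function $G$ is a test on $\Lambda_{3\ell}$ at scale $R/10$. Lemma \ref{lem:compare}(c) gives
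\[
|\Oc_0[G]|\le CR^{20\eta-2-3\beta}\le R^{-2-2\beta}.
\]

Suppose now that $r\ge100\ell$. Let $U=\Lambda_{R/4}\setminus\Lambda_{4r}$, and let $G'$ be $G$ evaluated after the colours in $U$ have been replaced by independent fair ones.

Condition on the noise at distance more than $r$ from $U$, and on any colours forced by the differences $\nabla_x\nabla_y$ in $\Oc_0$. By Lemma \ref{lem:compare}(b) with $n=r/10$, the conditional mean of $G-G'$ is at most $Cr^{-\beta/2}$ in absolute value. This conditional mean is a function of the link pattern of $\Lambda_r$ and of the noise outside $\Lambda_{r/2}$. Hence
\[
|\Oc_0[G-G']|\le Cr^{-\beta/2}a(u,r).
\]

After the replacement, three objects are independent: the colours in $\Lambda_{4r}$, the colours in $U$, and the pair formed by the colours outside $\Lambda_{R/4}$ and the noise outside $\Lambda_{R/2}$. Given the last of these, $G'$ is a function of the link pattern of $\Lambda_{R/4}$.

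The image of $\Oc_0$ on link patterns of $\Lambda_{4r}$ has total variation norm at most $a(u,r)$. Spread the mass of each pattern uniformly over the colourings of $\Lambda_{4r}$ that produce it. This does not change $\Oc_0[G']$. It gives a signed measure $h\,d\Pb_0$, where $h$ satisfies the hypotheses of Proposition \ref{prop:defect} and $\E_0|h|\le a(u,r)$. Therefore
\[
a(u,R)\le\big(C_1(16/M)^{2+c_0}+Cr^{-\beta/2}\big)\,a(u,r).
\]
Since $c_0>2\beta$, the bracket is at most $\frac12M^{-2-2\beta}$ if $M$ is large and then $R_0$ is large. This proves (H1) and completes the induction.\qed

\section{Crossing probabilities and the limit distributions}\label{s:final}

\begin{proof}[Proof of Theorem \ref{thm:cardy}]
Fix $\delta>0$. For each $Q_i$ choose polygonal quads $Q_i^\pm$, with sides parallel to the lattice directions and $|\pi(Q_i^\pm)-\pi(Q_i)|\le\delta$, such that for large $R$
\[
\Cross(RQ_i^-)\subseteq\Cross(RQ_i)\subseteq\Cross(RQ_i^+).
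\]
We leave enough room to round the sides of $RQ_i^\pm$ to lattice lines. Any event determined by the crossings of the rounded polygons is a test at scale $cR$. By Proposition \ref{prop:compare}, its probabilities under $\Pb$ and $\Pb_0$ differ by $o(1)$, uniformly in $f$.

By Smirnov's theorem, $\Cross(RQ_i^+)\setminus\Cross(RQ_i^-)$ then has probability at most $2\delta+o(1)$ under both laws. Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fisher}]
Fix $\delta>0$ and then a large ratio $M'$. By Proposition \ref{prop:compare} and a union bound, the following holds with probability $1-O(n^{-100})$. For every annulus of ratio $2$, $M'$ or $2M'$, centred in $\Lambda_{3n}$ and with inner radius between $n^\delta$ and $3n$, the $\Pb^g$-probabilities of the arm events and of a positive circuit are within $o(1)$ of their Bernoulli values.

Multiplying these probabilities over disjoint annuli and using \eqref{eq:exponents} gives upper bounds. Since $\delta$ is arbitrary,
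\begin{equation}\label{eq:upper}
\Pb(\A_1(0;1,n))\le n^{-5/48+o(1)},\quad
\Pb(0\leftrightarrow x)\le|x|^{-5/24+o(1)},\quad
\Pb(\A_3^+(0;2,n))\le n^{-2+o(1)},
\end{equation}
where $0\leftrightarrow x$ means that the two sites are in the same cluster. In particular all clusters are finite.

For a lower bound, glue positive crossings with positive circuits, using the FKG inequality for the product measure $\Pb^g$. This shows that a positive path joins $\Lambda_{n^\delta}$ to $\partial\Lambda_{3n}$ with $\Pb^g$-probability at least $n^{-5/48-C\delta}$.

Call $x$ a \emph{pinhole} if it is negative and the rest of $\Lambda_2(x)$ is positive. If the path above exists, then for some $x\in\Lambda_{n^\delta}$ a positive path joins $\partial\Lambda_3(x)$ to distance $2n$ from $x$ while avoiding $\Lambda_2(x)$. With probability tending to one, $|g|\le\sqrt{10\delta\log n}$ on $\Lambda_{2n^\delta}$. Then $x$ is a pinhole with $\Pb^g$-probability at least $n^{-C\delta}$, independently of that path. Summing over $x$ and using stationarity,
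\begin{equation}\label{eq:lower}
\Pb(0\text{ is a pinhole of a cluster of diameter}\ge n)\ge n^{-5/48-o(1)}.
\end{equation}

Let $\Cc$ be the cluster of the origin. For a translation-invariant property $\mathcal E$ of clusters, the density of clusters with that property is $\nu(\mathcal E)=\E[\one\{\Cc\in\mathcal E\}/|\Cc|]$. The field is ergodic, so $\mu_\Gamma$ and $\Psi$ exist and are the distributions of connectivity and area under $\nu$, normalised.

Every cluster is surrounded by exactly one adjacent cluster. So adjacent pairs have the same density as clusters, and the mean connectivity is two.

By \eqref{eq:upper} with $n=v^{48/91}$,
\begin{equation}\label{eq:volume}
\Pb(|\Cc|\ge v)\le\Pb(\A_1(0;1,n))+v^{-1}\sum_{x\in\Lambda_n}\Pb(0\leftrightarrow x)\le v^{-5/91+o(1)}.
\end{equation}
Hence $\nu(|\Cc|\ge v)\le v^{-96/91+o(1)}$. Connectivity and area are both at most $C|\Cc|$, which gives the two upper bounds.

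Take the leftmost of the lowest sites of a cluster of diameter at least $n$. In the half-plane bounded by the row just below it, the cluster does not touch the boundary. So it has a crossing cluster of the opposite colour on each side, and $\A_3^+(x;2,n/3)$ occurs at a neighbouring site $x$. By \eqref{eq:upper},
\[
\nu(\diam\Cc\ge n)\le n^{-2+o(1)}.
\]

Let $H(\Cc)\le|\Cc|$ be the number of pinholes of $\Cc$. By stationarity, the left side of \eqref{eq:lower} equals
\[
\E\Big[\frac{H(\Cc)}{|\Cc|};\ \diam\Cc\ge n\Big]\le k\,\nu(\diam\Cc\ge n)+\Pb(|\Cc|>v)+v\,\nu(H\ge k).
\]
Take $k=n^{91/48-\delta}$ and $v=n^{91/48+\delta}$. By the last two estimates and \eqref{eq:volume}, the first two terms on the right are negligible compared with \eqref{eq:lower}. So $\nu(H\ge k)\ge n^{-2-\delta-o(1)}$. Since $\delta$ is arbitrary, $\nu(H\ge k)\ge k^{-96/91-o(1)}$. Connectivity and area are both at least $cH$, which gives the two lower bounds.
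\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Fix a small $\theta>0$ and put $\delta=L^{-3/4+3\theta}$. Let $\psi$ be constant on $\{|\xi|\le1/L\}$ and zero elsewhere, with integral $\delta^2$. Then $\|\psi\|_{L^q}\le CL^{1/2+6\theta-2/q}$, which tends to zero as $L\to\infty$ because $q<4$.

Let $R=L^{1-\theta}$, and let $Q$ be a $2\times1$ rectangle, to be crossed the long way. Then $\pi(Q)<1/2$. The variable $g(0)$ has standard deviation $\delta$. With probability tending to one, $|g-g(0)|\le\delta L^{-\theta}\log L$ on $RQ$. So, with probability tending to one, $g$ has constant sign on $RQ$ and $|g|\ge R^{-3/4+\theta}$ there.

Bernoulli percolation with parameter $\frac12\pm s$ has correlation length $s^{-4/3+o(1)}$ \cite{Ke,SmWe}. Hence $\Cross(RQ)$ agrees with $\{g(0)>0\}$ up to an event of vanishing probability. Its probability tends to $1/2\neq\pi(Q)$.
\end{proof}

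\begin{proof}[Proof of Proposition \ref{prop:sample}]
Normalise $\int\varrho=1$. The sampled field is invariant under rotation by $2\pi/3$. Its spectral density is the Riemann sum
\[
\mathcal S_L\varrho(\xi)=\frac{A}{L^2}\sum_{k\in\T^*}\varrho\Big(\frac{\xi+k}L\Big),
\]
where $\T^*$ is the dual lattice and $A$ is the area of its fundamental cell.

Given $\delta>0$, our assumptions allow us to write $\varrho=\varrho_0+\varrho_1$ almost everywhere, where both terms are nonnegative, $\varrho_0$ is continuous with compact support, and
\[
\sum_{j\in\Z^2}\|\varrho_1\|_{L^q(j+[0,1]^2)}\le\delta .
\]
As $L\to\infty$, $\mathcal S_L\varrho_0$ converges uniformly to $\int\varrho_0\ge1-\delta$. Jensen's inequality on each unit square gives $\|\mathcal S_L\varrho_1\|_{L^q}\le C\delta$. So for large $L$ we have $\mathcal S_L\varrho=(1-2\delta)(1+\psi)$, with $\psi\ge0$ and $\|\psi\|_{L^q}\le C\delta$.
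\end{proof}

\begin{thebibliography}{AGMT16}

\bibitem[AGMT16]{AGMT} D.~Ahlberg, S.~Griffiths, R.~Morris and V.~Tassion. Quenched Voronoi percolation. \emph{Adv. Math.} 286, 2016.

\bibitem[BG17a]{BG} V.~Beffara and D.~Gayet. Percolation of random nodal lines. \emph{Publ. Math. IH\'ES} 126, 2017.

\bibitem[BG17b]{BG2} V.~Beffara and D.~Gayet. Percolation without FKG. arXiv:1710.10644.

\bibitem[BMR20]{BMR} D.~Beliaev, S.~Muirhead and A.~Rivera. A covariance formula for topological events of smooth Gaussian fields. \emph{Ann. Probab.} 48, 2020.

\bibitem[BMW19]{BMW} D.~Beliaev, S.~Muirhead and I.~Wigman. Mean conservation of nodal volume and connectivity measures for Gaussian ensembles. arXiv:1901.09000.

\bibitem[BS02]{BS02} E.~Bogomolny and C.~Schmit. Percolation model for nodal domains of chaotic wave functions. \emph{Phys. Rev. Lett.} 88, 2002.

\bibitem[BS07]{BS07} E.~Bogomolny and C.~Schmit. Random wavefunctions and percolation. \emph{J. Phys. A} 40, 2007.

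\bibitem[BW18]{BeWi} D.~Beliaev and I.~Wigman. Volume distribution of nodal domains of random band-limited functions. \emph{Probab. Theory Relat. Fields} 172, 2018.

\bibitem[CL06]{CL} L.~Chayes and H.~K. Lei. Cardy's formula for certain models of the bond-triangular type. arXiv:math-ph/0601023.

\bibitem[CNS01]{CNS} F.~Camia, C.~M. Newman and V.~Sidoravicius. Cardy's formula for some dependent percolation models. arXiv:cond-mat/0111293.

\bibitem[Fen26]{Fe} Y.~Feng. A heuristic derivation of Cardy's formula for the high-temperature Ising model. arXiv:2611.35535.

\bibitem[GPS13]{GPS} C.~Garban, G.~Pete and O.~Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.} 26, 2013.

\bibitem[Har74]{Ha} A.~B. Harris. Effect of random defects on the critical behaviour of Ising models. \emph{J. Phys. C} 7, 1974.

\bibitem[Kes87]{Ke} H.~Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.} 109, 1987.

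\bibitem[KS21]{KS} M.~Khristoforov and S.~Smirnov. Percolation and $O(1)$ loop model. arXiv:2111.15612.

\bibitem[KSS23]{KSS} M.~Khristoforov, M.~Skopenkov and S.~Smirnov. A generalization of Cardy's and Schramm's formulae. arXiv:2305.12368.

\bibitem[Led01]{Le} M.~Ledoux. \emph{The concentration of measure phenomenon}. Amer. Math. Soc., 2001.

\bibitem[LSW02]{LSW} G.~Lawler, O.~Schramm and W.~Werner. One-arm exponent for critical 2D percolation. \emph{Electron. J. Probab.} 7, 2002.

\bibitem[MRV23]{MRV} S.~Muirhead, A.~Rivera and H.~Vanneuville, with an appendix by L.~K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. \emph{Ann. Probab.} 51, 2023.

\bibitem[Nol08]{No} P.~Nolin. Near-critical percolation in two dimensions. \emph{Electron. J. Probab.} 13, 2008.

\bibitem[Ope26]{OAI} OpenAI. Cardy's formula for critical Poisson--Voronoi percolation. Preprint, github.com/openai/math, 2026.

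\bibitem[Pom92]{Po} Ch.~Pommerenke. \emph{Boundary behaviour of conformal maps}. Springer, 1992.

\bibitem[Smi01]{Sm} S.~Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris} 333, 2001.

\bibitem[SW01]{SmWe} S.~Smirnov and W.~Werner. Critical exponents for two-dimensional percolation. \emph{Math. Res. Lett.} 8, 2001.

\bibitem[SW19]{SaWi} P.~Sarnak and I.~Wigman. Topologies of nodal sets of random band-limited functions. \emph{Comm. Pure Appl. Math.} 72, 2019.

\bibitem[Wei84]{We} A.~Weinrib. Long-range correlated percolation. \emph{Phys. Rev. B} 29, 1984.

\end{thebibliography}

\end{document}
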